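\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}

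\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Resonance bands under averaged pinching]
{Resonance Bands of Convex Obstacles under Averaged Curvature Pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic bands of resonances of a strictly convex obstacle with
Dirichlet, Neumann or Robin boundary condition. For Gevrey regularity $s<3$ we
replace the pinched curvature condition by a condition on geodesic averages,
which always holds in the plane, and we show that this is impossible for $s>3$.
For smooth obstacles we widen the known gaps. In both settings we prove Weyl's
law in each band with the optimal remainder $O(R^{n-5/3})$.
\end{abstract}

\maketitle

\section{Introduction and Statement of the Results}
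\label{sec:intro}

Near the real axis, the resonances of a strictly convex obstacle are known to
split into cubic bands when the curvature of the boundary is pinched. In this
paper we show that for analytic obstacles, and more generally in the Gevrey
classes of order $s<3$, it is enough to pinch the averages of the curvature
along the geodesics of the boundary. We also sharpen the gaps and the counting
formula for smooth obstacles.

Let $\mathcal{O}\subset\mathbb{R}^n$, $n\ge2$, be a bounded convex obstacle
whose boundary $X$ is smooth and has positive second fundamental form $Q$. We
regard $Q$ as a function on $T^*X$. Let $\Sigma\subset T^*X$ be the unit
cosphere bundle and $\Phi^t$ the geodesic flow on it. On $\Sigma$ put
$\alpha=2^{-1/3}\cos(\pi/6)Q^{2/3}$, and let
\begin{equation}
\kappa=\min_\Sigma\alpha,\quad K=\max_\Sigma\alpha,\qquad
\kappa_*=\min_\nu\int\alpha\,d\nu,\quad K_*=\max_\nu\int\alpha\,d\nu,
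\end{equation}
where $\nu$ runs over the $\Phi^t$-invariant probability measures. Thus
$\kappa_*$ and $K_*$ are the extreme long time averages of $\alpha$, and
$\kappa\le\kappa_*\le K_*\le K$.

We consider $-\Delta$ on $\mathbb{R}^n\setminus\mathcal{O}$ with the Dirichlet
condition or with the Robin condition $\partial_ru+\eta u=0$. Here $r$ is the
distance to $\mathcal{O}$, and $\eta\in C^\infty(X;\mathbb{R})$ may vanish. We
call $X$ and $\eta$ the \emph{data}, and write $\cG^s$ for the Gevrey class of
order $s\ge1$. Let $0<\zeta_1<\zeta_2<\cdots$ be such that the $-\zeta_j$ are
the zeros of $\Ai$ in the Dirichlet case and of $\Ai'$ in the Robin case.
Resonances are the poles of the continuation of
$R(\lambda)=(-\Delta-\lambda^2)^{-1}$ from $\Im\lambda>0$. We only consider
those with $|\arg\lambda|<\pi/2$, we count them with multiplicity, and we
measure their depth by
\begin{equation*}
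Y(\lambda)=-\Im\lambda/(\Re\lambda)^{1/3}\ge0.
\end{equation*}

Sj\"ostrand--Zworski \cite{SZ2} (Dirichlet) and Jin \cite{J2} (Robin) proved
that the pointwise pinching condition
\begin{equation}
\label{pinch}
K\zeta_j<\kappa\zeta_{j+1}
\end{equation}
excludes resonances with large real part from the region
\begin{equation}
\label{oldgap}
K\zeta_j(\Re\lambda)^{1/3}+C\le-\Im\lambda\le\kappa\zeta_{j+1}(\Re\lambda)^{1/3}-C.
\end{equation}
They also counted the resonances with $|\lambda|\le R$ in each of the resulting
bands, with an error $o(R^{n-1})$. Our main result replaces $\kappa,K$ by
$\kappa_*,K_*$, in the hypothesis and in the conclusion.

\begin{thm}
\label{thm:main}
Let the data be of class $\cG^s$ with $s<3$, let $j\ge1$, and suppose that
\begin{equation}
\label{dynpinch}
K_*\zeta_j<\kappa_*\zeta_{j+1}.
\end{equation}
Then for every $\epsilon>0$ there is $C>0$ such that no resonance satisfies
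\begin{equation*}
\Re\lambda\ge C,\qquad K_*\zeta_j+\epsilon\le Y(\lambda)\le\kappa_*\zeta_{j+1}-\epsilon.
\end{equation*}
The same holds for $j=0$, with \eqref{dynpinch} and the lower bound on $Y$
omitted.
\end{thm}

If $n=2$ then $\kappa_*=K_*$, so all the gaps are open for every such obstacle.
In contrast, \eqref{pinch} fails for large $j$ unless $\mathcal{O}$ is a ball.
In any dimension, \eqref{dynpinch} allows $\max Q/\min Q$ to be arbitrarily
large; see the end of Section \ref{sec:bands}. For less regular data the averages
still give a gain.

\begin{thm}
\label{thm:smooth}
Let the data be smooth, let $j\ge1$ and $N>0$, and suppose that
$K\zeta_j\le\kappa\zeta_{j+1}$ and $K_*\zeta_j<a<b<\kappa_*\zeta_{j+1}$. There
is $C>0$ such that no resonance with $\Re\lambda\ge C$ satisfies
\begin{equation}
\label{newgap}
K\zeta_j(\Re\lambda)^{1/3}-(K\zeta_j-a)\tau\le-\Im\lambda\le
\kappa\zeta_{j+1}(\Re\lambda)^{1/3}+(b-\kappa\zeta_{j+1})\tau
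\end{equation}
for any $\tau\in[C,N\log\Re\lambda]$. If the data are of class $\cG^s$,
$s\ge3$, this holds for $\tau\in[C,c(\Re\lambda)^{1/s}]$ with some $c>0$.
\end{thm}

Taking $\tau=C$ recovers \eqref{oldgap}. We have $K_*<K$ unless $Q$ equals its
maximum along a whole geodesic, and similarly for $\kappa_*>\kappa$. When these
inequalities are strict, each edge of the gap moves outwards by any multiple of
$\log\Re\lambda$, and a gap is present even in the case of equality in
\eqref{pinch}.

Let $\mathcal{N}_y(R)$ be the number of resonances with $\Re\lambda\ge1$,
$|\lambda|\le R$ and $Y(\lambda)\le y$.

\begin{thm}
\label{thm:weyl}
Let $j\ge1$. Suppose either that the data are smooth and
$K\zeta_j<y<\kappa\zeta_{j+1}$, or that they are of class $\cG^s$, $s<3$, and
$K_*\zeta_j<y<\kappa_*\zeta_{j+1}$. Then
\begin{equation}
\label{weyl}
\mathcal{N}_y(R)=j\,c_XR^{n-1}+O(R^{n-5/3}),\qquad
c_X=(2\pi)^{1-n}\vol(B^{n-1}(0,1))\vol(X).
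\end{equation}
\end{thm}

By subtraction, a band between two consecutive gaps contains
$c_XR^{n-1}+O(R^{n-5/3})$ resonances. This applies in particular under the
hypotheses of \cite{SZ2} and \cite{J2}. The exponent is optimal. For the unit
ball the $j$-th band consists of the points
$\nu+2^{-1/3}e^{-2\pi i/3}\zeta_j\nu^{1/3}+O(\nu^{-1/3})$, $\nu=l+n/2-1$, with
the multiplicities of the spherical harmonics of degree $l$; see \cite{Ol}. This
produces a nonzero second term of order $R^{n-5/3}$, and the remainder
$O(R^{n-2})$ mentioned for the ball in \cite{J2} holds only after that term is
included. In the plane we can locate the individual resonances.

\begin{thm}
\label{thm:plane}
Let $n=2$ and let the data be of class $\cG^s$, $s<3$. Let $\bar q$ be the mean
of $(2Q)^{2/3}$ with respect to arc length, and $\nu_m=2\pi m/\vol(X)$. For each
$j\ge1$ and all large $m$ there are two resonances, possibly equal,
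\begin{equation}
\label{BS}
\lambda_{j,m}^\pm=\nu_m+\tfrac12e^{-2\pi i/3}\zeta_j\,\bar q\,\nu_m^{1/3}+O_j(m^{-1/3}).
\end{equation}
For every $y$, these account for all resonances with $Y(\lambda)\le y$ and large
real part. In particular the $j$-th band contains
$c_X(R+\frac14\zeta_j\bar qR^{1/3})+O(1)$ resonances with $|\lambda|\le R$.
\end{thm}

Our last result shows that the threshold $3$ cannot be raised. Identify $X$ with
$S^{n-1}$ by the Gauss map and expand functions in spherical harmonics,
$a=\sum a_l$. Let $\cE_s\subset\cG^s$ be the Hilbert space of real functions
with $\sum e^{2l^{1/s}}\|a_l\|^2_{L^2}<\infty$.

\begin{thm}
\label{thm:sharp}
Consider the Robin problem. Let $y_0$ be an endpoint of one of the intervals
$[\kappa\zeta_j,K\zeta_j]$ which belongs to none of the others, for instance
$y_0=\kappa\zeta_1$. Suppose that either
\begin{itemize}
\item[(a)] $X$ is smooth and $\cE=C^\infty(X;\mathbb{R})$, or
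\item[(b)] $X$ is of class $\cG^{s'}$ with $s'<3$, and $\cE=\cE_s$ with $s>3$.
\end{itemize}
Then for every $\eta$ in a residual subset of $\cE$ there are resonances
$\lambda_m$ with $\Re\lambda_m\to\infty$ and $Y(\lambda_m)\to y_0$.
\end{thm}

By (a), for every obstacle the constants $\kappa$ and $K$ in \eqref{oldgap} and
\eqref{newgap} are optimal for generic $\eta$. By (b), Theorems \ref{thm:main}
and \ref{thm:plane} are false for every $s>3$, already for ellipses with a Robin
coefficient in $\cG^s$. We do not decide the case $s=3$, and we prove no
analogue of Theorem \ref{thm:sharp} for the Dirichlet problem.

The region above the first band, which is the case $j=0$, has a longer history.
The constant $\kappa\zeta_1$ is due to Harg\'e--Lebeau \cite{HL} and
Sj\"ostrand--Zworski \cite{SZ1}, and for the Robin problem to Jin \cite{J1}, who
notes that the optimal constant is unknown in general. The averaged constant
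$\kappa_*\zeta_1$ goes back to Bardos--Lebeau--Rauch \cite{BLR} and Sj\"ostrand
\cite{S1} for analytic obstacles, and to Lascar--Lascar \cite{LL} for $s<3$. So
the new part of Theorem \ref{thm:main} is $j\ge1$. The expression \eqref{BS} is
the classical creeping wave formula of diffraction theory, and we claim no
novelty for it; for rigorous work on such waves see Babich--Grigoreva \cite{BG}
and Filippov--Zayaev \cite{FZ}. We include it to show that the list is complete
in every cubic region, and that the remainder in \eqref{weyl} is attained by
every planar obstacle of this regularity.

\subsection*{Outline of the proof}
In Section \ref{sec:prelim} we apply complex scaling with the angle $\pi/3$ of
\cite{HL} and conjugate by an exponential weight $e^{\tau G}$. Averaging with
weights of strength $h^{-1/3}$ is the idea of \cite{S1} and \cite{LL}. For
strengths $\log(1/h)$ and $h^{-1/s}$ in other problems see \cite{Ma}, \cite{Ro}
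and \cite{Xi}. To open a gap, one weight has to control both adjacent bands. It
is supplied by a version for flows of Bousch's bilateral Ma\~n\'e lemma
\cite{Bo}.

In Section \ref{sec:model} we study an Airy operator with operator coefficients,
whose modes can be separated by the spectral theorem. In Section
\ref{sec:compare} we show that it approximates the conjugated operator to order
$h^{2/3}$ in the norm resolvent sense. This takes the place of the Grushin
problems and the second microlocalization of \cite{SZ2} and \cite{J2}.

Section \ref{sec:proofs} proves Theorems \ref{thm:main}--\ref{thm:plane}. The
counting combines a deformation to constant coefficients with the finite rank
method of Markus--Matsaev \cite{MM}; see also \cite{S2}. Section \ref{sec:sharp}
proves Theorem \ref{thm:sharp}. It is an instance of spectral instability, in the
spirit of \cite{DSZ} and \cite{Ha}, and it uses the maximum principle in the
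manner of \cite{TZ}.

We use the standard semiclassical calculus on $X$ and the Sobolev spaces
$H_h^m=H^m_h(X)$ as in \cite{Zw}. All estimates are for sufficiently small $h$.

\section{Preliminaries and reduction of the problem}
\label{sec:prelim}

We write $\omega=e^{-2\pi i/3}$, $L=-h^2\Delta_X$, $p=|\xi|^2$ and
$\Sigma_w=\{p=w\}$. We put $\cX g=\frac12\{p,g\}$, so that $\cX$ generates
$\Phi^t$ on $\Sigma=\Sigma_1$.

\subsection{Complex scaling}
We use normal coordinates $(r,x)\in[0,\infty)\times X$ on the exterior domain.
Let $W>0$ be the Weingarten map, so that $Q=\langle W\xi,\xi\rangle$, and let
$J=\det(1+rW)$. Multiplication by $J^{1/2}$ is unitary onto
$\cH=L^2((0,\infty);L^2(X))$, and it turns $-\Delta$ into
\begin{equation*}
D_r^2+d^*(1+rW)^{-2}d+V(r),\qquad
V=J^{-1/2}\big(\partial_r^2-d^*(1+rW)^{-2}d\big)(J^{1/2}).
\end{equation*}
Here $d$ is the differential on $X$. The function $V$ is rational in $r$ and is
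$O(\langle r\rangle^{-2})$ for $\Re r\ge0$. The Robin condition becomes
$\partial_ru+ku=0$ with $k=\eta-\frac12\tr W$.

Let $\cV=\{u:u,\partial_ru,\langle r\rangle^{-1}du\in L^2\}$. In the Dirichlet
case we add the condition $u(0)=0$ and put $k=0$. For $|\Re\theta|<\pi/2$ let
$H_\theta$ be the operator associated with the following form on $\cV$:
\begin{equation}
\label{form}
\begin{split}
\mathfrak h_\theta(u,v)={}&e^{-2i\theta}\langle\partial_ru,\partial_rv\rangle
+\langle(1+e^{i\theta}rW)^{-2}du,dv\rangle\\
&+\langle V(e^{i\theta}r)u,v\rangle-e^{-i\theta}\langle ku(0),v(0)\rangle_{L^2(X)}.
\end{split}
\end{equation}
Put $H=H_{\pi/3}$. Unlike \cite{SZ1}, we keep the angle $\pi/3$ up to infinity,
so we recall the argument of Aguilar--Combes \cite{AC} in this setting.

\begin{prop}
\label{prop:scaling}
For $-\pi/3<\arg\lambda<2\pi/3$ the operator $H-\lambda^2:\cV\to\cV^*$ is
Fredholm of index zero. Such a $\lambda$ is a pole of $R$ if and only if
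$\lambda^2$ is an eigenvalue of $H$, and its multiplicity
$\rank\oint R(\lambda')2\lambda'd\lambda'$ equals the algebraic multiplicity of
that eigenvalue.
\end{prop}

\begin{proof}
The arguments of the eigenvalues of $(1+e^{i\theta}rW)^{-2}$ lie between $0$ and
$-2\Re\theta$. Hence
$\Re(e^{i\Re\theta}\mathfrak h_\theta(u,u))\ge c\|u\|_\cV^2-C\|u\|^2$, locally
uniformly in $\theta$. So on any relatively compact set of $\theta$, the inverse
$(H_\theta+C)^{-1}$ exists for large $C$ and is holomorphic in $\theta$.

Since $\bar\omega\lambda^2\notin[0,\infty)$, there is $|\beta_\infty|<\pi/2$
with $\Re(e^{i\beta_\infty}\bar\omega\lambda^2)<0$. Let $\beta(r)$ be smooth and
monotone, equal to $-\pi/3$ for $r\le r_0$ and to $\beta_\infty$ for
$r\ge2r_0$. We have $\bar\omega(1+e^{i\pi/3}rW)^{-2}=(rW)^{-2}(1+O(1/r))$, so
for large $r_0$
\begin{equation*}
\Re\langle(H-\lambda^2)u,\omega e^{-i\beta}u\rangle\ge
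c\|u\|^2_\cV-C\|u\|^2_{L^2(r\le2r_0)}.
\end{equation*}
The last term is compact on $\cV$. This gives the Fredholm property, and
$(H-\lambda^2)^{-1}$ is meromorphic in the sector.

Let $f,f'$ lie in the span of the functions $r^le^{-r^{5/4}}\phi(x)$, with
$l\ge0$ an integer and $\phi\in C^\infty(X)$. Then
$f_\theta(r)=e^{i\theta/2}f(e^{i\theta}r)$ is holomorphic with values in $\cH$
for $|\Re\theta|<2\pi/5$. For $\lambda^2$ large and negative,
\begin{equation*}
\langle(H_0-\lambda^2)^{-1}f,f'\rangle=
\langle(H_\theta-\lambda^2)^{-1}f_\theta,f'_{-\bar\theta}\rangle .
\end{equation*}
Indeed this holds for imaginary $\theta$ by a unitary dilation, and hence for
$\theta=\pi/3$. Now continue both sides in $\lambda$. Like the free resolvent,
$R(\lambda)$ continues as an operator $e^{-Nr}L^2\to e^{Nr}L^2$ for
$|\Im\lambda|<N$. The functions $f$ are dense in $e^{-Nr}\cH$, and the
$f_{\pm\pi/3}$ are dense in $\cH$, by density of polynomials for exponentially
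decaying weights. So the two resolvents have the same poles, and their residues
have the same rank.
\end{proof}

\subsection{Exponential weights}
The Gauss map $X\to S^{n-1}$ is a diffeomorphism with the regularity of $X$. We
use it to transport to $X$ the standard generators $Z_i$ of rotations. They span
$TX$, they are skew-adjoint for the round measure, and they commute with the
elliptic operator $\Lambda=1-h^2\sum Z_i^2$. We write $Z^\beta$ for an ordered
product of $|\beta|$ of them.

A \emph{weight} is a finite sum $G$ of products whose factors are
$h$-independent functions on $X$ with the regularity of the data, and operators
from the list
\begin{equation}
\label{letters}
\Lambda^{-1},\qquad hZ_i\Lambda^{-1},\qquad h^2Z_iZ_l\Lambda^{-1}.
\end{equation}
A weight is a pseudodifferential operator of order $0$, and we denote its
principal symbol by $g$. Its adjoint for the round measure is again a weight, and
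we call $G$ \emph{real} if it is self-adjoint in this sense. The coordinate
functions of $S^{n-1}$ and the symbols of \eqref{letters} embed $\Sigma$ in a
Euclidean space. So by the Weierstrass theorem, the restrictions $g|_\Sigma$ for
real weights $G$ are dense in $C^\infty(\Sigma;\mathbb{R})$.

We call $\tau\ge0$ \emph{admissible} if
\begin{equation*}
\tau\le
\begin{cases}
h^{-1/3}&\text{for data in }\cG^s,\ s<3,\\
ch^{-1/s}&\text{for data in }\cG^s,\ s\ge3,\\
N\log(1/h)&\text{for smooth data.}
\end{cases}
\end{equation*}
Here $N$ is arbitrary and fixed, and $c\le1$ is a small constant determined in
the next proof.

\begin{lem}
\label{lem:conj}
Let $G$ be a weight and $B=\sum_{|\beta|\le2}b_\beta(hZ)^\beta$, with
coefficients in a bounded subset of $\cG^s$, or of $C^\infty$ in the smooth case.
For admissible $\tau$,
\begin{equation*}
e^{\tau G}Be^{-\tau G}=B+\tau[G,B]+O(\tau^2h^2):H_h^m\to H_h^{m-2},\qquad m=0,1,2.
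\end{equation*}
Also $e^{\tau G}be^{-\tau G}=O(1)$ on $L^2(X)$ for functions $b$ in such a set.
\end{lem}

\begin{proof}
It suffices to treat $m=2$. The case $m=0$ then follows by taking adjoints, and
$m=1$ by interpolation. Put $c_l=\tau^l\|\ad_G^lB\|_{H^2_h\to L^2}/l!$. Since $G$
is bounded on $L^2$ and on $H_h^2$, Taylor's formula bounds the error by
\begin{equation}
\label{taylor}
c_2+\dots+c_{l_0-1}+e^{C\tau}c_{l_0}
\end{equation}
for any $l_0\ge3$. In the smooth case $c_l=O_l((\tau h)^l)$, and a large fixed
$l_0$ gives the result.

In the Gevrey case we claim that
\begin{equation}
\label{adbound}
\|\ad_G^lB\|_{H_h^2\to L^2}\le C^{l+1}h^l\,l!^s\qquad\text{for }l\le h^{-1/s}.
\end{equation}
Granting this, take $l_0=\lfloor h^{-1/s}\rfloor$ and $\tau\le ch^{-1/s}$, a
range which contains $[0,h^{-1/3}]$ when $s<3$. Then
$c_l\le C(C\tau h)^ll!^{s-1}$. The ratio of two consecutive bounds is
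$C\tau hl^{s-1}\le Cc\le e^{-1}$ for small $c$. So \eqref{taylor} is at most
$C\tau^2h^2(1+e^{C\tau-l_0})=O(\tau^2h^2)$.

To prove \eqref{adbound}, let $a$ be a coefficient of $B$ or a function occurring
in $G$. In an analytic chart of the sphere, Cauchy's estimates give
$Z^\beta=\sum c_{\beta\gamma}\partial^\gamma$ with
$|c_{\beta\gamma}|\le C^{|\beta|}|\beta|!/|\gamma|!$. Hence the functions
\begin{equation*}
a_\beta=C^{-|\beta|-1}|\beta|!^{-s}Z^\beta a
\end{equation*}
are bounded by $1$ for a suitable $C$. Call $a_\beta$ a letter of degree
$|\beta|+1$, and call the operators \eqref{letters} letters of degree $1$. A
word is a product of letters, and its degree is the sum of their degrees. Every
word has norm at most $1$ on $L^2(S^{n-1})$. The size of a linear combination of
words is the sum of the moduli of its coefficients.

Two functions commute. The commutator of two operators \eqref{letters} is
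$h\Lambda^{-2}$ times a polynomial of degree at most $3$ in $hZ$, so it has
bounded degree and size $O(h)$. If $T=P\Lambda^{-1}$ is one of \eqref{letters},
then
\begin{equation*}
[T,a_\beta]=[P,a_\beta]\Lambda^{-1}-T[\Lambda,a_\beta]\Lambda^{-1}.
\end{equation*}
In each resulting term, one or two derivatives fall on $a_\beta$, and each of
them comes with a factor $h$. Thus the commutator of a letter of $G$ with a letter
of degree $e$ has degree at most $e+C$ and size at most $C(he^s+h^2e^{2s})$. By
the Leibniz rule and $\sum e_i^s\le(\sum e_i)^s$, the same bounds hold for $\ad_G$
of any word of degree $e$.

Finally, $B=B_0\Lambda$ and $[G,\Lambda]=G_1\Lambda$, where $B_0$ and
$G_1=G-\Lambda G\Lambda^{-1}$ have bounded degree and sizes $O(1)$ and $O(h)$. So
$\ad_G^lB=B_l\Lambda$ with $B_{l}=[G,B_{l-1}]+B_{l-1}G_1$. By induction $B_l$ has
degree $O(l)$. As long as $hl^s\le1$, its size is at most $Chl^s$ times that of
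$B_{l-1}$. This proves \eqref{adbound}. For a function $b$ we repeat the argument
without the factor $\Lambda$.
\end{proof}

The symbol of the weight will come from the following lemma; compare \cite{Bo}.

\begin{lem}
\label{lem:mane}
Let $f_-<f_+$ be continuous functions on $\Sigma$ such that
$\int f_-d\nu<0<\int f_+d\nu$ for every invariant probability measure $\nu$. Then
there is a real weight with $f_-<\cX g<f_+$ on $\Sigma$.
\end{lem}

\begin{proof}
By density it suffices to find $g\in C^\infty(\Sigma;\mathbb{R})$. The set
$U=\{f\in C(\Sigma;\mathbb{R}):f_-<f<f_+\}$ is open, convex and nonempty. Suppose
that it misses the subspace $\cX C^\infty(\Sigma;\mathbb{R})$. The Hahn--Banach
theorem then gives a signed measure $\nu\ne0$ which annihilates this subspace and
is nonnegative on $U$. It is invariant, and so are the two parts $\nu_\pm$ of its
Jordan decomposition. Since they are mutually singular,
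\begin{equation*}
0\le\inf_{f\in U}\int f\,d\nu=\int f_-\,d\nu_+-\int f_+\,d\nu_-<0,
\end{equation*}
a contradiction.
\end{proof}

\subsection{The rescaled operator}
Fix a weight $G$, acting in the variable $x$ only, and an admissible $\tau$. Put
$\sigma=\tau h^{1/3}\in[0,1]$. We make the unitary change of variables
$r=h^{2/3}t$, write $u'=\partial_tu$, and define
\begin{equation*}
\cP=h^{-2/3}\,e^{\tau G}(h^2H-1)e^{-\tau G}.
\end{equation*}
The operators $e^{\pm\tau G}$ and their adjoints preserve $\cH$ and $\cV$. So the
eigenvalues $z$ of $\cP$ correspond to the resonances $\lambda$, with
multiplicities, through
\begin{equation}
\label{zlambda}
h^2\lambda^2=1+h^{2/3}z.
\end{equation}
Let $B(r)=h^2d^*(1+e^{i\pi/3}rW)^{-2}d+h^2V(e^{i\pi/3}r)$ and
$B_\tau=e^{\tau G}Be^{-\tau G}$. Then
\begin{equation}
\label{Pform}
\langle\cP u,v\rangle=\omega\langle u',v'\rangle
+h^{-2/3}\langle(B_\tau(r)-1)u,v\rangle-h^{2/3}\langle k_\tau u(0),v(0)\rangle_{L^2(X)},
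\end{equation}
where $k_\tau=e^{-i\pi/3}e^{\tau G}ke^{-\tau G}$. The coefficients of
$\langle r\rangle^2B(r)$, $r\ge0$, form a bounded set in the class of the data.
So Lemma \ref{lem:conj} gives $k_\tau=O(1)$ and, from $H_h^m$ to $H_h^{m-2}$ with
$m=0,1,2$,
\begin{equation}
\label{Btau}
h^{-2/3}(B_\tau(r)-B(r))=\sigma h^{-1}[G,B(r)]+O(h^{2/3}\langle r\rangle^{-2})
=O(\langle r\rangle^{-2}).
\end{equation}
Moreover $B(r)=L+\omega r\widehat Q+O(r^2+h^2)$, where $\widehat Q=2h^2d^*Wd$ has
principal symbol $2Q$. The principal symbol of $h^{-1}[G,L]$ is $2i\cX g$.

In Sections \ref{sec:model} and \ref{sec:compare} we assume that
\begin{equation}
\label{range}
\tfrac34\le w\le\tfrac54,\qquad z_w=h^{-2/3}(w-1),\qquad|z-z_w|\le C_1,
\end{equation}
with $C_1$ arbitrary and fixed. Constants are independent of $h,w,z$ and $\tau$.

\section{The model Airy problem}
\label{sec:model}

Let $\mu>0$ and $\varphi$ be smooth functions on $T^*X$, each equal to a constant
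outside a compact set. Let $M=\Op_h(\mu)$, taken self-adjoint, and
$F=\Op_h(\varphi)$. Then $C^{-1}\le M\le C$. The model operator is
\begin{equation*}
\cM=S+\omega A+F,\qquad S=h^{-2/3}(L-1),\qquad A=D_t^2+tM.
\end{equation*}
Its domain $\cD$ consists of the $u$ with $u,u'',tu,Su\in\cH$ which satisfy
$u(0)=0$ in the Dirichlet case and $u'(0)=0$ in the Robin case. Our estimates are
uniform along the compact one-parameter families of $(\mu,\varphi)$ used later. We
fix $C_0\ge\|F\|+1$.

\subsection{Basic estimates}

\begin{lem}
\label{lem:basic}
The operator $\cM$ has compact resolvent, $\cM^*=S+\bar\omega A+F^*$ on $\cD$, and
$\|(\cM-z_w-iC_0)^{-1}\|\le1$. For $u\in\cD$, and $f=(\cM-z)u$ or $f=(\cM-z)^*u$,
\begin{equation}
\label{basic}
\|u''\|+\|tu\|+\|(S-z_w)u\|\le C(\|u\|+\|f\|).
\end{equation}
\end{lem}

\begin{proof}
Let $f=(\cM-z)u$; the other case is symmetric. We have
\begin{equation}
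\label{imag}
-\Im\langle f,u\rangle=\tfrac{\sqrt3}2\langle Au,u\rangle-\Im\langle Fu,u\rangle+\Im z\,\|u\|^2.
\end{equation}
Hence $\|u'\|\le C(\|u\|+\|f\|)$, and $\|u\|\le\|f\|$ if $\Im z\ge C_0$. Pairing
instead with $\min(t,T)u$ and letting $T\to\infty$ gives
\begin{equation*}
\|tu\|^2\le C(\|u\|+\|f\|)\|tu\|+C\|u\|\|u'\|,
\end{equation*}
which bounds $tu$. This in turn bounds $(S-z_w+\omega D_t^2)u$. Now
\eqref{basic} follows from the spectral theorem, since
$|a+\omega b|\ge c(|a|+|b|)$ for real $a,b$.

When $M=1$ and $F=0$, the map $\cM-z_w-iC_0:\cD\to\cH$ is bijective by the spectral
theorem. The estimates above are uniform along the segment from $(1,0)$ to $(M,F)$,
so bijectivity persists. The same applies to the formal adjoint, which is
therefore the adjoint. Finally, the inclusion $\cD\subset\cH$ is compact.
\end{proof}

\subsection{Airy modes}
Let $e_i$ be the real normalized multiple of $\Ai(t-\zeta_i)$ on $(0,\infty)$. For
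$m>0$ the functions $e_i(t;m)=m^{1/6}e_i(m^{1/3}t)$ form an orthonormal basis of
eigenfunctions of $D_t^2+mt$, with eigenvalues $\zeta_im^{2/3}$. Define
\begin{equation*}
I_i:L^2(X)\to\cH,\quad (I_i\phi)(t)=e_i(t;M)\phi,\qquad
\pi_i=I_iI_i^*,\qquad\Pi_j=\sum_{i\le j}\pi_i,
\end{equation*}
with $\Pi_0=0$. By the spectral theorem for $M$, the $I_i$ are isometries, $\cH$ is
the orthogonal sum of their ranges, and $AI_i=\zeta_iI_iM^{2/3}$.

\begin{lem}
\label{lem:comm}
For each fixed $i$, in operator norm,
\begin{equation*}
SI_i-I_iS=O(h^{1/3}),\qquad FI_i-I_iF=O(h),\qquad I_i^*SI_i-S=O(h^{4/3}),
\end{equation*}
and the second bound also holds for $F^*$. Consequently $[\cM,\pi_i]=O(h^{1/3})$
and, with $\cM_i=S+\omega\zeta_iM^{2/3}+F$,
\begin{equation}
\label{intertwine}
\cM I_i=I_i\cM_i+O(h^{1/3}),\qquad I_i^*\cM=\cM_iI_i^*+O(h^{1/3}).
\end{equation}
\end{lem}

\begin{proof}
Cutting off in $m$ near the spectrum of $M$, we write
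$e_i(t;M)=\int\hat e(t,\theta)e^{i\theta M}d\theta$, where
$\|\hat e(\cdot,\theta)\|_{L^2}$ decays rapidly in $\theta$. By Duhamel's formula
$\|[T,e^{i\theta M}]\|\le|\theta|\,\|[T,M]\|$. Since $[S,M]=O(h^{1/3})$ and
$[F,M]=O(h)$, the first two bounds follow. For the third, $\int e_i(t;M)^2dt=1$
gives
\begin{equation*}
I_i^*SI_i-S=-\frac12\int_0^\infty\big[e_i(t;M),[e_i(t;M),S]\big]\,dt.
\end{equation*}
We apply Duhamel's formula twice and use $[M,[M,S]]=O(h^{4/3})$.
\end{proof}

\subsection{Separation of the modes}
The position of $z$ relative to the $i$-th mode is measured by the real symbol
\begin{equation*}
d_i=\tfrac{\sqrt3}2\zeta_i\mu^{2/3}-\Im\varphi+\Im z .
\end{equation*}

\begin{lem}
\label{lem:gap}
Let $\cK=O(1)$ be a self-adjoint operator on $\cH$ which commutes with every
$\pi_i$. Let $0<\delta\le1$, $u\in\cD$ and $f=(\cM+\cK-z)u$.

{\rm(a)} If $j\ge0$ and $d_{j+1}\ge\delta$ on $\Sigma_w$, then
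$\delta\|(1-\Pi_j)u\|\le C(\|f\|+h^{1/3}\|u\|)$.

{\rm(b)} If $j\ge1$ and $d_j\le-\delta$ on $\Sigma_w$, then
$\delta\|\Pi_ju\|\le C(\|f\|+h^{1/3}\|u\|)$.
\end{lem}

\begin{proof}
For (a) put $v=(1-\Pi_j)u\in\cD$. Lemma \ref{lem:comm} gives
$\|(\cM+\cK-z)v\|\le\|f\|+Ch^{1/3}\|u\|$. On the range of $1-\Pi_j$ we have
$A\ge\zeta_{j+1}M^{2/3}$, and $M^{2/3}=\Op_h(\mu^{2/3})+O(h)$. So by \eqref{imag},
\begin{equation*}
-\Im\langle(\cM+\cK-z)v,v\rangle\ge\Re\langle\Op_h(d_{j+1})v,v\rangle-Ch\|v\|^2.
\end{equation*}
Write $d_{j+1}=\tilde d+b\,(p-w)$, where $\tilde d\ge\delta$ everywhere and $b$ is
a symbol of order $-2$. To obtain $\tilde d-\delta$, extend
$(d_{j+1}-\delta)|_{\Sigma_w}$ to be homogeneous of degree $0$ and cut it off near
$\Sigma_w$. By the sharp G\aa rding inequality, the right side above is at least
\begin{equation*}
(\delta-Ch)\|v\|^2-Ch^{2/3}\|(S-z_w)v\|\|v\|.
\end{equation*}
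Since $\|(S-z_w)v\|\le C(\|u\|+\|f\|)$ by \eqref{basic}, this proves (a). For (b)
take $v=\Pi_ju$, use $A\le\zeta_jM^{2/3}$ on the range of $\Pi_j$, and reverse the
signs.
\end{proof}

\section{Comparison with the model}
\label{sec:compare}

\subsection{An estimate for the full operator}
Let $\rho(t)=1+\min(t,h^{-2/3})$.

\begin{lem}
\label{lem:apriori}
If $u$ is in the domain of $\cP$ and $f=(\cP-z)u$, then
\begin{equation*}
\|u'\|+\|\rho u\|+\|u(0)\|_{L^2(X)}\le C(\|u\|+\|f\|).
\end{equation*}
\end{lem}

\begin{proof}
Put $\|u\|_*=\|u\|+\|f\|$, $\nabla u=\langle r\rangle^{-1}h\,du$ and
$m(r)=(1+e^{i\pi/3}rW)^{-2}$. In this proof $|\cdot|$ and $(\cdot,\cdot)$ refer to
$L^2(X)$. Let $\phi(t)$ be bounded and Lipschitz. We take $v=\bar\phi u$ in
\eqref{Pform}, and use \eqref{Btau} and $|u(0)|^2\le2\|u\|\|u'\|$. This gives
\begin{equation}
\label{multiplier}
\begin{split}
\Re\int\phi\,&\Big[\omega|u'|^2+h^{-2/3}\big((m\,h\,du,h\,du)-w|u|^2\big)\Big]dt\\
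&\le C(\|\phi'\|_\infty+|\phi(0)|)\|u\|\|u'\|
+C\int|\phi|\big(|f||u|+|u|^2+|\nabla u|^2\big)dt.
\end{split}
\end{equation}
First take $\phi=h^{2/3}e^{i\pi/3}$. Since $\Re(e^{i\pi/3}\omega)=\frac12$ and
$\Re(e^{i\pi/3}m)\ge c\langle r\rangle^{-2}$, we get $\|\nabla u\|\le C\|u\|_*$.

Next, for $y\ge0$,
\begin{equation*}
-\Im(1+e^{i\pi/3}y)^{-2}=\frac{\sqrt3\,(y+y^2/2)}{(1+y+y^2)^2}.
\end{equation*}
So for a small fixed $\epsilon>0$ the function $\phi_0=i-\epsilon\min(r,1)$
satisfies
\begin{equation*}
\Re(\phi_0\omega)\ge c,\qquad\Re(\phi_0m)\ge c\min(r,1)\langle r\rangle^{-2},\qquad
\Re(-\phi_0w)\ge c\min(r,1).
\end{equation*}
Take $\phi=\rho\phi_0$, whose derivative is bounded uniformly in $h$. We have
$h^{-2/3}\min(r,1)=\rho-1$ and $\rho^2\le2\rho(\rho-1)+1$. So \eqref{multiplier}
and the first step give
\begin{equation*}
\|u'\|^2+\|\rho u\|^2+\|\rho\nabla u\|^2\le
C\|u\|_*\big(\|u\|_*+\|u'\|+\|\rho u\|+\|\rho\nabla u\|\big),
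\end{equation*}
and the lemma follows.
\end{proof}

\subsection{Approximation of the resolvent}
We say that $\cM$ \emph{matches} $\cP$ at the energy $w$ if
\begin{equation}
\label{match}
\mu=2Q\quad\text{and}\quad\varphi=2i\sigma\cX g\quad\text{on }\Sigma_w .
\end{equation}
We assume this for the rest of the section.

\begin{prop}
\label{prop:compare}
Let $z_0=z_w+iC_0$. Then $\cP-z_0$ is invertible, and
\begin{equation*}
\|(\cP-z_0)^{-1}-(\cM-z_0)^{-1}\|\le Ch^{2/3}.
\end{equation*}
\end{prop}

\begin{proof}
Let $u$ be in the domain of $\cP$ and $f=(\cP-z_0)u$, normalized by
$\|u\|+\|f\|=1$. Let $\psi\in\cH$ have norm $1$, and put $v=(\cM^*-\bar z_0)^{-1}\psi$.
Let $\chi=\chi(L)$, where $\chi\in C_c^\infty(\mathbb{R};\mathbb{R})$ equals $1$ on
$[0,2]$. We shall test the equation for $u$ against
\begin{equation*}
v_1=\chi v,\qquad v_2=(S+\bar\omega D_t^2-\bar z_0)^{-1}(1-\chi)\psi,
\end{equation*}
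where $D_t^2$ carries the boundary condition of $\cD$. By \eqref{basic} and the
spectral theorem,
\begin{equation}
\label{v12}
\|v-v_1\|+\|(1+L)v_2\|\le Ch^{2/3},\qquad\|v_l''\|+\|v_l(0)\|_{L^2(X)}\le C.
\end{equation}
Put $E(t)=h^{-2/3}(B_\tau(r)-L)^*$. Integrating by parts in \eqref{Pform}, and
bounding the boundary term by Lemma \ref{lem:apriori}, we get for $l=1,2$
\begin{equation}
\label{tested}
\langle f,v_l\rangle=\langle u,(S+\bar\omega D_t^2-\bar z_0+E)v_l\rangle+O(h^{2/3}).
\end{equation}
By \eqref{Btau}, $\|E(t)\|_{H^2_h\to L^2}\le C\rho(t)$. Since $\|\rho u\|\le C$, it
follows from \eqref{v12} that
\begin{equation}
\label{high}
\langle f,v_2\rangle=\langle u,(1-\chi)\psi\rangle+O(h^{2/3}).
\end{equation}

For $v_1$ we claim that, with all norms taken in $L^2(X)$,
\begin{equation}
\label{error}
\|(E(t)-\bar\omega tM-F^*)\chi v(t)\|\le
Ch^{2/3}\rho(t)\big((1+t)\|v(t)\|+\|(S-z_w)v(t)\|\big).
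\end{equation}
For $t\ge h^{-2/3}$ this is clear, because $h^{2/3}\rho\ge1$ and the left side is
at most $Ct\|v(t)\|$. For $t\le h^{-2/3}$, \eqref{Btau} and the expansion of $B(r)$
give
\begin{equation*}
E(t)=\bar\omega t\widehat Q+(\sigma h^{-1}[G,L])^*+O(h^{2/3}(1+t)^2):H^2_h\to L^2.
\end{equation*}
By \eqref{match}, the operators $(\widehat Q-M)\chi$ and
$(\sigma h^{-1}[G,L]-F)^*\chi$ have compactly supported principal symbols which
vanish on $\Sigma_w$. So each of them has the form $O(1)(L-w)+O(h)$, with bounds on
$L^2(X)$. As $L-w=h^{2/3}(S-z_w)$, this proves \eqref{error}.

Now $(\cM^*-\bar z_0)\chi v=\chi\psi+[\bar\omega tM+F^*,\chi]v=\chi\psi+O(h)$. So
\eqref{tested}, \eqref{error}, \eqref{basic} and $\|\rho u\|\le C$ give
$\langle f,v_1\rangle=\langle u,\chi\psi\rangle+O(h^{2/3})$. Adding \eqref{high}
and using \eqref{v12}, we obtain
$\langle u,\psi\rangle=\langle f,v\rangle+O(h^{2/3})$. Since $\psi$ is arbitrary,
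\begin{equation*}
\|u-(\cM-z_0)^{-1}f\|\le Ch^{2/3}(\|u\|+\|f\|).
\end{equation*}
Hence $\|u\|\le2\|f\|$. By Proposition \ref{prop:scaling} the operator $\cP-z_0$
has index zero, so it is invertible, and the estimate follows.
\end{proof}

\begin{cor}
\label{cor:transfer}
Let $(\mathcal A,\mathcal B)$ be $(\cP,\cM)$ or $(\cM,\cP)$, and let $\cK=O(1)$ be
an operator of finite rank on $\cH$.

{\rm(a)} If $f=(\mathcal A+\cK-z)u$, there is $\tilde u$ in the domain of
$\mathcal B$ with
\begin{equation*}
\|\tilde u-u\|+\|(\mathcal B+\cK-z)\tilde u-f\|\le Ch^{2/3}(\|u\|+\|f\|).
\end{equation*}

{\rm(b)} If $\|(\mathcal B+\cK-z)^{-1}\|\le N$ with $1\le N\le C^{-1}h^{-2/3}$, then
$\mathcal A+\cK-z$ has an inverse of norm at most $2N$, and the two inverses differ
by at most $Ch^{2/3}N^2$.

{\rm(c)} Suppose that $\cK$ is also as in Lemma \ref{lem:gap}, and that
$d_j\le-\delta$ and $d_{j+1}\ge\delta$ on $\Sigma_w$, where
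$Ch^{1/3}\le\delta\le1$. For $j=0$ the first inequality is omitted. Then
$\cM+\cK-z$ and $\cP+\cK-z$ have inverses of norm at most $C/\delta$.
\end{cor}

\begin{proof}
For (a) take $\tilde u=(\mathcal B-z_0)^{-1}(\mathcal A-z_0)u$, and note that
$(\mathcal B+\cK-z)\tilde u-f=(\cK+z_0-z)(\tilde u-u)$. In the situation of (b),
this gives
\begin{equation*}
\|u-(\mathcal B+\cK-z)^{-1}f\|\le CNh^{2/3}(\|u\|+\|f\|),
\end{equation*}
and (b) follows because the index is zero. Part (c) follows from Lemma
\ref{lem:gap} and (b).
\end{proof}

For a real weight and a model which matches at $w=1$, we have
\begin{equation}
\label{dreal}
d_i=2(\zeta_i\alpha-\sigma\cX g)+\Im z\quad\text{on }\Sigma .
\end{equation}

\section{Proof of the theorems}
\label{sec:proofs}

\subsection{Resonance bands}
\label{sec:bands}
We prove Theorems \ref{thm:main} and \ref{thm:smooth} together. Let
$K_*\zeta_j<a\le b<\kappa_*\zeta_{j+1}$. For $y\in[a,b]$, Lemma \ref{lem:mane}
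applies to $f_-=\zeta_j\alpha-y$ and $f_+=\zeta_{j+1}\alpha-y$. By compactness
there are $\epsilon_0\in(0,1)$ and finitely many real weights such that, for each
$y\in[a,b]$, one of them satisfies
\begin{equation}
\label{twosided}
\zeta_j\alpha-\cX g\le y-\epsilon_0,\qquad
\zeta_{j+1}\alpha-\cX g\ge y+\epsilon_0\qquad\text{on }\Sigma.
\end{equation}
Given $\lambda$, put $h=1/\Re\lambda$, $Y=Y(\lambda)$ and $w=1$. Then
\eqref{zlambda} gives $z=-2iY-h^{2/3}Y^2$.

For Theorem \ref{thm:main}, let $Y\in[a,b]$. Take $\tau=h^{-1/3}$, so that
$\sigma=1$, and take the weight attached to $y=Y$. By \eqref{dreal} and
\eqref{twosided}, Corollary \ref{cor:transfer}(c) applies with
$\delta=\epsilon_0$. So $\lambda$ is not a resonance when $h$ is small. For $j=0$
we take $a=0$, and for $f_-$ a large negative constant.

For Theorem \ref{thm:smooth}, the given $\tau$ is admissible. With
$\sigma=\tau h^{1/3}$, condition \eqref{newgap} says that $Y=(1-\sigma)y'+\sigma y$
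for some $y'\in[K\zeta_j,\kappa\zeta_{j+1}]$ and $y\in[a,b]$. With the weight
attached to $y$,
\begin{equation*}
\tfrac12d_i=(1-\sigma)(\zeta_i\alpha-y')+\sigma(\zeta_i\alpha-\cX g-y).
\end{equation*}
Hence $d_j\le-\delta$ and $d_{j+1}\ge\delta$ on $\Sigma$, with
$\delta=\epsilon_0\tau h^{1/3}$. Corollary \ref{cor:transfer}(c) applies once
$\tau\ge C$. \qed

\medskip
Here are the examples promised in the introduction. Let
$b\in C_c^\infty(\mathbb{R}^{n-1})$ satisfy $b''<\mathrm{Id}$, with the largest
eigenvalue of $b''$ close to $1$ at some point. Perturb the unit sphere to the
radial graph of $1+\epsilon^2b(x/\epsilon)$, where $x$ are normal coordinates. Its
second fundamental form is $\mathrm{Id}-b''(x/\epsilon)+O(\epsilon)$, so
$\max Q/\min Q$ is as large as we wish. Its metric tends to the round one in $C^1$,
so a geodesic arc of length $1$ spends time $O(\epsilon)$ in the perturbed cap. Thus
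the averages of $\alpha$ over such arcs differ by $O(\epsilon)$, and
$K_*/\kappa_*=1+O(\epsilon)$. Both properties survive approximation in $C^3$ by an
analytic hypersurface. So \eqref{dynpinch} can hold for any prescribed finite set
of $j$ while \eqref{pinch} fails for every $j$.

\subsection{Weyl's law}
We prove Theorem \ref{thm:weyl}. In the smooth case take $G=0$. In the Gevrey case
take $\sigma=1$ and a weight satisfying \eqref{twosided}. Choose $\mu,\varphi$ so
that \eqref{match} holds for all $w\in[\frac34,\frac54]$. To each $z$ we attach
$w=1+h^{2/3}\Re z$.

Choose a constant $q_0$ with
$\frac{\sqrt3}2\zeta_jq_0<2y<\frac{\sqrt3}2\zeta_{j+1}q_0$. For $0\le\theta\le1$
let $\cM^\theta$ be the model with
\begin{equation*}
\mu_\theta^{2/3}=(1-\theta)\mu^{2/3}+\theta q_0,\qquad\varphi_\theta=(1-\theta)\varphi.
\end{equation*}
The symbols $d_i$ are affine in $\theta$. So there is $\delta\in(0,\frac14)$ such
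that, for all $\theta$,
\begin{equation}
\label{strip}
d_j\le-\delta,\quad d_{j+1}\ge\delta\quad\text{on }\Sigma_w,\qquad
\text{if }|w-1|\le\delta\text{ and }|\Im z+2y|\le\delta.
\end{equation}
Let $0<\ell\le\delta_1h^{-2/3}$, where $\delta_1<\delta$ will be small and fixed. We
shall count the eigenvalues of $\cP$ in
\begin{equation*}
\Omega=\{0<\Re z<\ell,\ -2y<\Im z<C_0\}.
\end{equation*}
For $c\in\{0,\ell\}$ put $U_c=\{|\Re z-c|<1,\ -2y-\delta<\Im z<C_0+1\}$. By
\cite{Ho}, the number of eigenvalues of $\sqrt{-\Delta_X}$ in $[0,R]$ is
\begin{equation}
\label{hormander}
c_XR^{n-1}+O(R^{n-2}).
\end{equation}
So $S$ has $O(N_h)$ eigenvalues within a bounded distance of $0$ or $\ell$, where
$N_h=h^{5/3-n}$.

\smallskip
\emph{Step 1: a finite rank perturbation.}
Let $C_2$ be a large constant. Define $\psi:\mathbb{R}\to[-2C_2,2C_2]$ by letting
$E+\psi(E)$ be a point closest to $E$ among those at distance at least $C_2$ from
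$\{0,\ell\}$. With the isometries $I_i$ of $\cM^\theta$, put
\begin{equation*}
\cK^\theta=\sum_{i\le j}I_i\,\psi(S)\,I_i^*.
\end{equation*}
This operator is self-adjoint, has norm at most $2C_2$ and rank $O(N_h)$, and
commutes with the $\pi_i$ of $\cM^\theta$. We claim that
\begin{equation}
\label{contour}
\|(\cM^\theta+\cK^\theta-z)^{-1}\|\le C,\qquad z\in\partial\Omega\cup U_0\cup U_\ell.
\end{equation}
On the top side of $\Omega$ this follows from \eqref{imag}, and on the bottom side
from \eqref{strip} and Lemma \ref{lem:gap}. Let $z\in U_c$ and
$f=(\cM^\theta+\cK^\theta-z)u$. Since $d_{j+1}$ increases with $\Im z$, Lemma
\ref{lem:gap}(a) bounds $(1-\Pi_j)u$. For $i\le j$, \eqref{intertwine} gives
\begin{equation*}
I_i^*f=(S+\psi(S)-c)I_i^*u+(\omega\zeta_iM^{2/3}+F+c-z)I_i^*u+O(h^{1/3})\|u\|.
\end{equation*}
The first operator on the right is bounded below by $C_2$ in modulus, while the norm
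of the second is bounded independently of $C_2$. For large $C_2$ we get
$\|I_i^*u\|\le\|f\|+Ch^{1/3}\|u\|$, and \eqref{contour} follows.

\smallskip
\emph{Step 2: counting for the perturbed operator.}
The family $\cM^\theta+\cK^\theta:\cD\to\cH$ is continuous in $\theta$. By
\eqref{contour}, the rank of its Riesz projection for $\Omega$ does not depend on
$\theta$. At $\theta=1$ the operator $M$ is scalar and $F=0$. The modes $i>j$ then
lie below $\Omega$, and the modes $i\le j$ have the eigenvalues
$E+\psi(E)+\omega\zeta_iq_0$, $E\in\spec S$. So the rank is
\begin{equation}
\label{count}
j\,\#(\spec S\cap[0,\ell])+O(N_h).
\end{equation}
Put $\cK=\cK^0$. By Corollary \ref{cor:transfer}(b), \eqref{contour} also holds for
$\cP+\cK$, and its resolvent differs from that of $\cM^0+\cK$ by $O(h^{2/3})$ on
$\partial\Omega$. The Riesz projections therefore differ by at most
$Ch^{2/3}(\ell+1)$, which is less than $1$ if $\delta_1$ is small. Hence
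\eqref{count} is also the number of eigenvalues of $\cP+\cK$ in $\Omega$.

\smallskip
\emph{Step 3: removing the perturbation.}
Let $T(z)=\cK(\cP+\cK-z)^{-1}$ and $D(z)=\det(1-T(z))$. By the
Weinstein--Aronszajn formula \cite[IV.6]{Ka}, the order of $D$ at a point is its
multiplicity as an eigenvalue of $\cP$ minus its multiplicity as an eigenvalue of
$\cP+\cK$. We show that $\arg D$ changes by $O(N_h)$ along each side of $\Omega$.

On the horizontal sides, the arguments above also show that $\cP+\beta\cK-z$ has a
uniformly bounded inverse for every $\beta\in[0,1]$. So $1-T(z)$ has no eigenvalue
in $(-\infty,0]$ there. The sum of the principal arguments of its eigenvalues is
then a continuous branch of $\arg D$, and it is bounded by $\pi\rank\cK$.

In $U_c$ the function $D$ is holomorphic and $|D|\le e^{CN_h}$. On the top side of
$\Omega$ we have $D^{-1}=\det(1+\cK(\cP-z)^{-1})$, so $|D|\ge e^{-CN_h}$ there. By
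Jensen's formula, $D$ has $O(N_h)$ zeros in any fixed compact part of $U_c$. In
particular
\begin{equation}
\label{local}
\#\{z\in\spec\cP:|\Re z-c|\le\tfrac12,\ -2y\le\Im z\le C_0\}=O(N_h).
\end{equation}
After an arbitrarily small shift, $D$ has no zero on the vertical sides. On such a
side, normalize $D$ by a unimodular constant so that it is positive at the top
point. Then $\Re D$ extends holomorphically from the side by reflection, with the
same upper and lower bounds. So it has $O(N_h)$ zeros on the side, and $\arg D$
changes by $O(N_h)$. Thus \eqref{count} is also the number of eigenvalues of $\cP$
in $\Omega$.

\smallskip
\emph{Step 4: summation.}
Let $R<R'\le(1+\delta_2)R$ with $\delta_2$ small and fixed. Take $h=1/R$ and
$\ell=h^{-2/3}(h^2R'^2-1)$. For bounded $Y(\lambda)$ and $\Re\lambda$ comparable to
$R$, \eqref{zlambda} gives
\begin{equation*}
\Re z=h^{-2/3}\big((h\Re\lambda)^2-1\big)+O(h^{2/3}),\qquad
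\Im z=-2(h\Re\lambda)^{4/3}Y(\lambda).
\end{equation*}
So the arc $\{Y=y,\ R\le\Re\lambda\le R'\}$ is mapped into the strip in
\eqref{strip}, which contains no eigenvalues of $\cP$. By \eqref{count},
\eqref{local} and \eqref{hormander}, the number of resonances with
$R<\Re\lambda\le R'$ and $Y\le y$ is
\begin{equation*}
j\,c_X(R'^{\,n-1}-R^{n-1})+O(R^{n-5/3}).
\end{equation*}
We sum over a geometric sequence of such intervals. Since $n-5/3>0$ and
$|\lambda|=\Re\lambda+O(1)$ in this region, we obtain \eqref{weyl}. \qed

\subsection{Planar obstacles}
We prove Theorem \ref{thm:plane}. Fix $j$, let $x$ be arc length, and put
$q(x)=(2Q)^{2/3}|_\Sigma$. Take $h=1/\nu_m$, $\sigma=1$ and $w=1$. Then $0$ is a
double eigenvalue of $S$. The other eigenvalues have modulus at least
$(1-o(1))\Delta_h$, where $\Delta_h=4\pi h^{1/3}/\vol(X)$.

The equation $2ig_0'=-\omega\zeta_j(q-\bar q)$ has a complex periodic solution
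$g_0\in\cG^s$. The symbol of $hZ_1\Lambda^{-1}$ is odd in $\xi$ and does not vanish
on $\Sigma$. So a weight of the form $a(x)hZ_1\Lambda^{-1}$ has $g=\pm g_0$ on
$\{\xi=\pm1\}$, and then $\cX g=g_0'$ on $\Sigma$. Hence, for any $\mu$ equal to
$2Q$ on $\Sigma$, the model with
\begin{equation}
\label{phi2}
\varphi=-\omega\zeta_j(\mu^{2/3}-\bar q)
\end{equation}
matches $\cP$. Write $z=\omega\zeta_j\bar q+z'$ with $|z'|\le\delta$, where $\delta$
is small and fixed. Then $d_i=\frac{\sqrt3}2(\zeta_i-\zeta_j)\mu^{2/3}+\Im z'$. So
for $f=(\cM-z)u$, Lemma \ref{lem:gap} gives
\begin{equation}
\label{offmode}
\|(1-\pi_j)u\|\le C(\|f\|+h^{1/3}\|u\|).
\end{equation}
By \eqref{phi2} and Lemma \ref{lem:comm},
\begin{equation*}
I_j^*f=(S-z')I_j^*u+(I_j^*S-SI_j^*)u+O(h)\|u\|.
\end{equation*}
The operator $I_j^*S-SI_j^*$ is $O(h^{1/3})$, and it is $O(h^{4/3})$ on the range of
$\pi_j$. So $\|(S-z')I_j^*u\|\le C(\|f\|+h^{2/3}\|u\|)$. Together with
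\eqref{offmode}, this gives
\begin{equation}
\label{res2}
\|(\cM-z)^{-1}\|\le\frac{C}{\dist(z',\spec S)}\qquad
\text{if }\dist(z',\spec S)\ge C_3h^{2/3},
\end{equation}
for every sufficiently large $C_3$, with $C$ independent of $C_3$.

By Corollary \ref{cor:transfer}(b), $\cP-z$ is invertible for the same $z$. The
Riesz projections of $\cP$ and $\cM$ for the disc $|z'|<C_3h^{2/3}$ differ by
$O(1/C_3)$, so they have the same rank when $C_3$ is large. The estimate
\eqref{res2} remains valid as we deform $\mu^{2/3}$ linearly to $\bar q$, keeping
\eqref{phi2}. At the end of this deformation the variables separate, and the rank is
$2$. By \eqref{zlambda}, these two eigenvalues of $\cP$ give the resonances
\eqref{BS}.

Conversely, let $\lambda$ be a resonance with $Y(\lambda)\le y$ and large real part.
We have $\kappa_*=K_*=\frac{\sqrt3}4\bar q$, so Theorem \ref{thm:main} gives
$Y(\lambda)=\kappa_*\zeta_j+o(1)$ for one of finitely many $j$. While $z'$ is
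bounded, increasing $m$ by one decreases $\Re z'$ by $(1+o(1))\Delta_h$. So we can
choose $m$ with $|\Re z'|\le\frac23\Delta_h$, and then $\Im z'=o(1)$. Since
$\dist(z',\spec S)<C_3h^{2/3}$, it follows that $|z'|<C_3h^{2/3}$. Thus $\lambda$ is
one of the $\lambda^\pm_{j,m}$. The counting formula follows from \eqref{BS}. \qed

\section{Sharpness of the regularity assumption}
\label{sec:sharp}

We prove Theorem \ref{thm:sharp}, writing $1/s=0$ in case (a). Let $y_0$ be an
endpoint of the $j$-th interval. For large $m$, let $\mathcal U_m$ be the set of
$\eta\in\cE$ which have a resonance with $\Re\lambda>m$ and $|Y(\lambda)-y_0|<1/m$.
It is open, because isolated eigenvalues persist under small perturbations of the
form \eqref{form}. So it is enough to show that $\mathcal U_m$ is dense.

Suppose it is not. Then there is a finite sum of spherical harmonics $\eta$ such that
\begin{equation}
\label{hyp}
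\eta+a\notin\mathcal U_m\quad\text{whenever }a\in\cE,\ \|a\|_\cE\le1.
\end{equation}
Here $\|\cdot\|_\cE\ge\|\cdot\|_\infty$ is a multiple of some $C^l$ norm in case (a),
and of the Hilbert norm in case (b). We shall deduce an upper bound for the resolvent
with this $\eta$, and then contradict it with a quasimode.

\subsection{A resolvent bound}

\begin{prop}
\label{prop:upper}
Assume \eqref{hyp} and let $\vartheta>1/s$. There is $\delta>0$ such that
$\|(H-\lambda^2)^{-1}\|\le\exp((\Re\lambda)^\vartheta)$ when
$|Y(\lambda)-y_0|\le\delta$ and $\Re\lambda$ is large.
\end{prop}

\begin{proof}
Take $h=1/\Re\lambda$, $G=0$ and $w=1$. Let $D$ and $D_0$ be the discs with center
$-2iy_0$ and radii $8\delta$ and $4\delta$. The point corresponding to $\lambda$ lies
in $D_0$. For small $\delta$, none of the coefficients $\eta+a$ in \eqref{hyp}
produces an eigenvalue in $D$. Let $\gamma u=u(0)$, and put
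\begin{equation*}
\cR(z)=(\cP-z)^{-1}:\cV^*\to\cV,\qquad
\Gamma(z)=e^{-i\pi/3}h^{2/3}\gamma\cR(z)\gamma^*.
\end{equation*}
Then $\Gamma(z)$ is a compact operator on $L^2(X)$, holomorphic in $D$. Both $\cR$
and $\Gamma$ are equal to their transposes. Below, operator norms refer to $\cH$ and
$L^2(X)$.

Let $z_-$ correspond under \eqref{zlambda} to a fixed large negative value
$\lambda^2=-C$, and put $\cR_-=\cR(z_-)$. Then $\cR_-=O(h^{-C}):\cV^*\to\cV$, and
$(z-z_-)\cR_-$ is $(H+C)^{-1}$ times a scalar of size $O(h^{-2})$.

\smallskip
\emph{Step 1: the boundary controls the resolvent.} We claim that, in $D$,
\begin{equation}
\label{control}
\|\cR\|+\|\cR\gamma^*\|\le h^{-C}(1+\|\Gamma\|).
\end{equation}
Since $y_0$ belongs only to the $j$-th interval, $d_{j+1}>0$ on $\Sigma$ for
$z\in\overline D$ when $\delta$ is small, and also $d_{j-1}<0$ if $j\ge2$. By Lemma
\ref{lem:gap} and Corollary \ref{cor:transfer}(a), \eqref{offmode} holds for
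$f=(\cP-z)u\in\cH$. With Lemma \ref{lem:apriori} and the trace inequality, this gives
\begin{equation*}
\|\gamma(1-\pi_j)u\|^2\le C(\|f\|+h^{1/3}\|u\|)(\|f\|+\|u\|).
\end{equation*}
On the other hand $\gamma\pi_ju=e_j(0)M^{1/6}I_j^*u$, and $e_j(0)\ne0$. Therefore
\begin{equation}
\label{observe}
\|u\|\le C(\|f\|+\|\gamma u\|).
\end{equation}
Applied to $u=(\cR-\cR_-)\gamma^*\phi$, for which $f=(z-z_-)\cR_-\gamma^*\phi$, this
gives the bound on $\cR\gamma^*$. Applied to $u=\cR f$, it gives
$\|\cR\|\le C(1+\|\gamma\cR\|)=C(1+\|\cR\gamma^*\|)$.

\smallskip
\emph{Step 2: spectral radii.} We claim that the spectral radius satisfies
\begin{equation}
\label{spr}
\spr(a\Gamma(z))\le h^{-C}\|a\|_\cE,\qquad a\in\cE,\ z\in D_0.
\end{equation}
If $a\Gamma(z)\phi=\phi\ne0$, then by \eqref{Pform} the function $\cR(z)\gamma^*\phi$
is an eigenfunction for the coefficient $\eta+a$. Applying this to real multiples of
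$a$, we see that for $\|a\|_\cE\le1$ and $z\in D$ the spectrum of $a\Gamma(z)$ lies in
$\mathbb{C}\setminus\{t\in\mathbb{R}:|t|\ge1\}$. Let $\Psi$ map this domain
conformally onto the unit disc, with $\Psi(0)=0$. By Vesentini's theorem \cite{Ve},
the spectral radius of a holomorphic family of bounded operators is subharmonic. So
$z\mapsto\spr\Psi(a\Gamma(z))$ is subharmonic and at most $1$ in $D$.

Since $y_0$ is an endpoint, Corollary \ref{cor:transfer}(c) gives $\|\cR\|\le C$ on
a fixed smaller disc $D'\subset D$. By the resolvent identity
$\|\Gamma\|\le h^{-C'}$ on $D'$. If $\|a\|_\cE\le h^{C'+1}$, our subharmonic function
is therefore at most $\frac12$ on $D'$. By the maximum principle it is bounded on
$D_0$ by a constant less than $1$, which depends only on the discs. So
$\spr(a\Gamma)\le C$ on $D_0$ for these $a$, and \eqref{spr} follows by homogeneity.

\smallskip
\emph{Step 3: frequency localization.} Fix $\epsilon>0$ with
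$(1+3\epsilon)/s<\vartheta$. Let $\chi$ be the spectral projection of
$\sqrt{-\Delta_X}$ for the interval $[0,h^{-1-\epsilon}]$. We have
\begin{equation*}
\cR=\sum_{i<l}(z-z_-)^i\cR_-^{i+1}+(z-z_-)^l\cR_-^l\cR .
\end{equation*}
By elliptic regularity up to the boundary, the trace of $(H+C)^{-l}$ is bounded from
$\cH$ to $H^{2l-1}(X)$. So
$(1-\chi)\gamma(z-z_-)^l\cR_-^l=O_l(h^{2l\epsilon-C})$, with $C$ independent of $l$.
Using \eqref{control} and taking transposes, we find that for every $N$
\begin{equation}
\label{freq}
\|\Gamma-\chi\Gamma\chi\|\le h^{-C_N}+h^N\|\Gamma\|.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} By \eqref{control} it suffices to prove
$\|\Gamma\|\le\exp(\frac12h^{-\vartheta})$ on $D_0$. Suppose that this fails along a
sequence of $h\to0$ and $z\in D_0$. By \eqref{freq} we then have
$\Gamma=\chi\Gamma\chi+O(h^\infty)\|\Gamma\|$. Let $\mathbf k(x,x')$ be the kernel of
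$\chi\Gamma\chi$. It is smooth and symmetric. Let $|\mathbf k|$ attain its maximum
$m_0$ at $(x_1,x_2)$. Then $\|\Gamma\|\le Cm_0$, and by Bernstein's inequality
$\mathbf k$ has Lipschitz constant at most $Ch^{-1-\epsilon}m_0$.

By rescaling a fixed bump function, choose real $L^2$-normalized $b_1,b_2$ with
disjoint supports, where $b_i$ is supported within $h^{1+2\epsilon}$ of $x_i$. Up to
$o(1)$ in norm, $m_0^{-1}(b_1+b_2)\Gamma(b_1+b_2)$ is the operator on the span of
$b_1,b_2$ with the matrix $\mathbf n=(\mathbf k(x_i,x_l)/m_0)_{i,l}$, extended by
zero. Likewise $m_0^{-1}b_i\Gamma b_i$ is $\mathbf n_{ii}$ times the projection onto
$b_i$, up to $o(1)$. The entries of $\mathbf n$ have modulus at most $1$, and
$|\mathbf n_{12}|=|\mathbf n_{21}|=1$. So either $|\mathbf n_{ii}|\ge\frac12$ for some
$i$, or $|\det\mathbf n|\ge\frac34$. Pass to a subsequence along which $\mathbf n$
converges. Since a nonzero eigenvalue persists under small perturbations, one of
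$b=b_1,\,b_2,\,b_1+b_2$ satisfies
\begin{equation*}
\spr(b^2\Gamma)=\spr(b\Gamma b)\ge m_0/4 .
\end{equation*}
The argument is unaffected if we truncate the expansion of $b$ in spherical harmonics
at degree $h^{-1-3\epsilon}$, because this changes $b$ by $O(h^\infty)$ uniformly.
After the truncation, $a=b^2$ has degree at most $2h^{-1-3\epsilon}$, so
$\|a\|_\cE\le h^{-C}\exp(Ch^{-(1+3\epsilon)/s})$. Now \eqref{spr} contradicts
$Cm_0\ge\exp(\frac12h^{-\vartheta})$.
\end{proof}

\subsection{Flattening the edge of the band}
We treat $y_0=\kappa\zeta_j$. The case $y_0=K\zeta_j$ is the same, with minima
replaced by maxima and with the signs of $g$ and of the imaginary shifts reversed. Fix
$\vartheta$ and an integer $l\ge1$ such that
\begin{equation}
\label{exponents}
\frac1s<\vartheta<\frac{2l}{3(2l+1)},
\end{equation}
with $l=1$ in case (a). This is where we use $s>3$. Let $\rho_0\in\Sigma$ be a minimum
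point of $\alpha$.

\begin{lem}
\label{lem:flat}
Assume \eqref{hyp}. There is a real weight $G$, with $G=0$ in case {\rm(a)}, for which
the following holds with $\sigma=1$. The function $\zeta_j\alpha-\cX g$ attains its
minimum over $\Sigma$ at $\rho_0$, and exceeds it by $O(\dist(\cdot,\rho_0)^{2l})$. On
a fixed closed disc with center
\begin{equation*}
z_*=\big(\omega\zeta_j(2Q)^{2/3}+2i\cX g\big)(\rho_0)
\end{equation*}
we have $\|(\cP-z)^{-1}\|\le\exp(Ch^{-\vartheta})$, and also $d_{j-1}<0$ on $\Sigma$ if
$j\ge2$.
\end{lem}

\begin{proof}
In case (a) this is Proposition \ref{prop:upper}. In case (b) the data are of class
$\cG^{s'}$, so $\tau=h^{-1/3}$ is admissible for every weight.

Let $\epsilon>0$ be small, $f=\zeta_j\alpha-y_0\ge0$ and
$f_0=\dist(\cdot,\rho_0)^{2l}$. Fix $T>0$ with $\Phi^T\rho_0\ne\rho_0$. Let
$0\le\chi\le1$ be a cutoff equal to $1$ near $\rho_0$, with support so small that
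$f,f_0\le\epsilon$ on it and $\Phi^T\rho_0\notin\supp\chi$. Put
$f_1=\chi(f+\epsilon-f_0)$, so that $0\le f_1\le2\epsilon$, and
$g_0=-\int_0^Tf_1\circ\Phi^t\,dt$. Then $|\cX g_0|\le2\epsilon$ and
\begin{equation*}
f+\epsilon-\cX g_0=(1-\chi)(f+\epsilon)+\chi f_0+f_1\circ\Phi^T.
\end{equation*}
This function is positive away from $\rho_0$ and equals $f_0$ near $\rho_0$.
Approximate $g_0$ in $C^{2l+2}$ by the symbol $g$ of a real weight with the same
$(2l+1)$-jet at $\rho_0$. This is possible because a dense linear subspace is dense in
every closed affine subspace of finite codimension. We obtain the first assertion,
together with $|\cX g|\le3\epsilon$ and $\Im z_*=-2y_0+2\epsilon$.

Let $\cR(z)$ still denote the resolvent without a weight. For $|z-z_*|\le\epsilon$
consider the holomorphic function
\begin{equation*}
\mathcal F(\theta)=e^{\theta h^{-1/3}G}\,\cR\big(z+20i\epsilon(\theta-1)\big)\,e^{-\theta h^{-1/3}G},
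\qquad0\le\Re\theta\le2,\quad|\Im\theta|\le h^{-1/6}.
\end{equation*}
If $12\epsilon<\delta$, Proposition \ref{prop:upper} bounds the middle factor by
$\exp(2h^{-\vartheta})$. So $\|\mathcal F\|\le\exp(Ch^{-1/3})$ on the whole rectangle.
Since $G$ is real, $e^{itG}$ is bounded uniformly in $t\in\mathbb{R}$. Hence
$\|\mathcal F\|\le C\exp(2h^{-\vartheta})$ on $\Re\theta=0$. On $\Re\theta=2$ we use
Corollary \ref{cor:transfer}(c) with the weight $2G$ and an energy $w=1+O(h^{1/2})$. By
\eqref{dreal}, $d_j\ge21\epsilon-12\epsilon-o(1)$ on $\Sigma_w$, and $d_{j-1}\le-c$
when $\epsilon$ is small. So $\|\mathcal F\|\le C$ there.

The harmonic measure of the two short sides, seen from $\theta=1$, is
$O(\exp(-ch^{-1/6}))$. Since $\log\|\mathcal F\|$ is subharmonic, we conclude that
$\|\mathcal F(1)\|\le\exp(Ch^{-\vartheta})$. Finally $\mathcal F(1)=(\cP-z)^{-1}$.
\end{proof}

\subsection{End of the proof}
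Let $\cP$ be as in Lemma \ref{lem:flat}, and let $\cM$ match it at $w=1$. Consider the
part of the disc in that lemma where $\Im(z-z_*)<h^\vartheta$. On its straight boundary
$d_j\ge h^\vartheta\gg h^{1/3}$, so $\|(\cP-z)^{-1}\|\le Ch^{-\vartheta}$ there by
Corollary \ref{cor:transfer}(c). The circular boundary has harmonic measure
$O(h^\vartheta)$ seen from $z_*$. So the maximum principle gives
$\|(\cP-z_*)^{-1}\|\le Ch^{-\vartheta}$, and Corollary \ref{cor:transfer}(b) gives
\begin{equation}
\label{upperM}
\|(\cM-z_*)^{-1}\|\le Ch^{-\vartheta}.
\end{equation}

Put $b=\omega\zeta_j\mu^{2/3}+\varphi-z_*$. On $\Sigma$ we have
$\Im b=O(\dist(\cdot,\rho_0)^{2l})$. Near the base point $x_0$ of $\rho_0$, choose real
solutions of
\begin{equation*}
|d\psi|=1,\quad(x_0,d\psi(x_0))=\rho_0,\qquad
2\langle d\psi,d\psi_1\rangle=-\Re b(x,d\psi).
\end{equation*}
Let $\beta=1/(3(2l+1))$, let $\chi_0\ne0$ be a bump function, and in local coordinates
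set
\begin{equation*}
\phi=\chi_0\big(h^{-\beta}(x-x_0)\big)\exp\big(i(\psi+h^{2/3}\psi_1)/h\big).
\end{equation*}
Then, in $L^2(X)$,
\begin{equation*}
S\phi=2\langle d\psi,d\psi_1\rangle\phi+O(h^{1/3-\beta})\|\phi\|,\qquad
\Op_h(b)\phi=b(x,d\psi)\phi+O(h^{2/3})\|\phi\|.
\end{equation*}
On the support of $\phi$ we have $\Im b(x,d\psi)=O(h^{2l\beta})$, and
$2l\beta=\frac13-\beta$. So \eqref{intertwine} gives
\begin{equation*}
\|(\cM-z_*)I_j\phi\|\le Ch^{2l\beta}\|I_j\phi\|.
\end{equation*}
By \eqref{exponents}, this contradicts \eqref{upperM} for small $h$. Hence
$\mathcal U_m$ is dense, and Theorem \ref{thm:sharp} follows. \qed

\end{document}
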